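\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\gap}{\operatorname{gap}}

\title[Localization in the impurity band]{Localization in the Whole Impurity Band of the Dilute Anderson--Bernoulli Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $d\ge2$, $\lambda>0$ and $0<p<1$, let
\[
H=-\Delta-\lambda\one_\Xi\qquad\text{on }\ell^2(\Z^d),
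\]
where each site belongs to $\Xi$ independently with probability $p$. When $\lambda>4d$, the spectrum consists of the impurity band $[-\lambda,4d-\lambda]$ and the host band $[0,4d]$. We prove that for small $p$ the whole impurity band is spectrally and dynamically localized. No exceptional energies are removed. In particular, the result covers the binding energy of a single impurity, at which every impurity is resonant. The proof compares the Green function with a random Euclidean assignment problem, whose correlations are controlled by a \emph{cutting estimate}. It also uses a discrete unique continuation principle for decaying waves, which gives a count of large values with the full exponent $d$.
\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

Let $\Xi\subset\Z^d$ contain each site independently with probability $p$, and call its elements \emph{impurities}. We study the Anderson--Bernoulli operator
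\[
H=-\Delta-\lambda\one_\Xi,\qquad (\Delta u)(x)=\sum_{|y-x|_1=1}\bigl(u(y)-u(x)\bigr).
\]
Up to an additive constant, this is $-\Delta+\lambda V$ with $\PP(V_x=0)=p$ and $\PP(V_x=1)=1-p$. Its spectrum is almost surely $[-\lambda,4d-\lambda]\cup[0,4d]$. For $\lambda>4d$ these intervals are disjoint, and the first is the \emph{impurity band}. Our question is whether all states in this band are localized when the impurities are dilute.

Theorem~\ref{thm:main} shows that they are, in every dimension $d\ge2$. More generally, for every $\lambda>0$, any compact interval of negative energies is localized once $p$ is small.

Transport in an impurity band was one of the motivations of Anderson's paper \cite{Anderson}. Lifshitz \cite{Lifshitz} analyzed the case in which the impurities are identical and only their positions are random. The classical proofs of localization at large disorder \cite{FS,AM} need a regular single-site law, as does the recent proof of pure point spectrum in the plane at every disorder \cite{OpenAI}. For Bernoulli potentials, localization at all energies is known in dimension one \cite{CKM}.

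In higher dimensions, progress has come through unique continuation. Bourgain and Kenig \cite{BK} proved localization near the bottom of the spectrum in the continuum. The lattice version was proved by Ding and Smart for $d=2$ \cite{DS}, by Li and Zhang for $d=3$ \cite{LZ}, and by Li, Liu, and Zhang in all dimensions \cite{LLZ}. The last work followed Li's unique continuation theorem on a simplex \cite{LiSimplex} and its quantitative form due to Liu, Shi, and Zhang \cite{LSZ}. These two papers identify $\lceil d/2\rceil$ as the optimal exponent for the number of large values of a general solution.

Less is known away from the spectral edge. Imbrie \cite{Imbrie} proved localization at all energies and large disorder for potentials that take many values, and left the two-valued case open. Li \cite{Li2D} treated the symmetric Bernoulli potential on $\Z^2$ at large disorder, outside neighborhoods of finitely many exceptional energies. To our knowledge, localization throughout a spectral band has not been proved before for a Bernoulli potential on $\Z^d$ with $d\ge2$. We note the limits of the present result. The threshold for $p$ depends on $\lambda$, so Li's case $p=1/2$ is not covered, and we make no claim about the host band.

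We now explain the difficulty. The Bernoulli results in $d\ge2$ quoted above start from a regime in which resonant regions are rare. This fails in the center of the impurity band. All impurities bind a state at the same energy $E_0$, and at $E_0$ every one of them is resonant. The only source of disorder is then the tunneling amplitude, which decays exponentially with distance. Lowering $p$ does not make the resonances sparser relative to their typical spacing $\ell\approx p^{-1/d}$. After rescaling by $\ell$, they always form approximately a Poisson process of unit intensity.

What lowering $p$ does achieve is to spread the amplitudes over many orders of magnitude. A determinant of such amplitudes is dominated by its largest terms, and these solve an assignment problem for the Poisson points. This is a rigorous form of the pairing picture in \cite{Lifshitz,BL}. Decay of the Green function becomes the statement that long alternating paths are expensive. We prove this by cutting a path and ending it in a small odd cycle. Correlation decay for optimal matchings has been studied in the mean-field setting by W\"astlund \cite{Wastlund}, and uniqueness for lattice monomer--dimer ground states by Krishnan and Ray \cite{KR}. We use neither result.

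This gives an initial estimate at a length only logarithmically larger than $\ell$. At such lengths the existing Bernoulli multiscale analysis does not apply. It relies on changing the potential at sites where a solution is large, and a given site carries an impurity only with probability $\ell^{-d}$. One therefore needs at least $\ell^d$ large values, with an amplitude loss nearly linear in $\ell$ in the exponent. The exponent $\lceil d/2\rceil$ rules this out for general solutions. We show that it holds for waves that decay into an empty half-space, and we arrange the induction so that only such waves are needed.

Section~\ref{sec:main} states the theorem and the estimates behind it. Sections~\ref{sec:assign} and~\ref{sec:cut} study the assignment problem, and Section~\ref{sec:initial} derives the initial estimate. Section~\ref{sec:uc} proves the unique continuation principle, which Section~\ref{sec:res} uses to remove resonances. Section~\ref{sec:proof} completes the proof.

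\section{Main result and the assignment method}\label{sec:main}

\subsection{Notation and main theorem}

We write $|x|$ for the maximum norm and $B(x,r)$ for the closed cube of radius $r$, in $\Z^d$ or $\R^d$. A \emph{box} is a product of intervals. Fix $d\ge2$, $\lambda>0$ and a compact interval $I\subset(-\infty,0)$. Unless stated otherwise, the constants $C,c>0$ depend only on $d,\lambda,I$. Put $\ell=\lceil p^{-1/d}\rceil$.

\begin{theorem}[Localization in the impurity band]\label{thm:main}
There is $p_0=p_0(d,\lambda,I)>0$ such that the following hold for $0<p<p_0$.
\begin{enumerate}
\item Almost surely, $H$ has pure point spectrum in $I$, and every eigenfunction with eigenvalue in $I$ decays exponentially.
\item For every $n\ge1$ there is $C_{n,p}<\infty$ such that
\[
\EE\sup_{|f|\le1}\bigl|\langle\delta_x,f(H)\one_I(H)\delta_y\rangle\bigr|\le C_{n,p}(1+|x-y|)^{-n},\qquad x,y\in\Z^d .
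\]
\end{enumerate}
For $\lambda>4d$ one may take $I=[-\lambda,4d-\lambda]$.
\end{theorem}

\subsection{From determinants to assignments}

For $E\in I$, let $g(x)=(-\Delta-E)^{-1}(x,0)$ and
\[
\rho(x)=\max\Bigl\{k\cdot x:\ \sum_{i=1}^d2(\cosh k_i-1)\le -E\Bigr\}.
\]
The convex body in this formula has an analytic boundary of positive curvature. Hence $\rho$ is a norm, it is analytic off the origin, and its Hessian is positive in the directions transverse to $x$. We use the classical bounds
\begin{equation}\label{eq:g}
c(1+|x|)^{-d}e^{-\rho(x)}\le g(x)\le Ce^{-\rho(x)};
\end{equation}
see \cite{MS} for precise asymptotics. All these statements are uniform in $E\in I$. Indeed, for $k=\nabla\rho(x)$, the number $e^{k\cdot x}g(x)$ is the Green function of the walk with jump rates $e^{\pm k_i}$. This walk drifts in the direction of $x$, and \eqref{eq:g} follows from the local limit theorem.

For a finite set $Y\subset\Z^d$, let $M_Y=(g(x-y)-\lambda^{-1}\delta_{xy})_{x,y\in Y}$. If $M_Y$ is invertible and $g$ also denotes convolution with $g$, then
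\begin{equation}\label{eq:BS}
(-\Delta-\lambda\one_Y-E)^{-1}=g-g\one_YM_Y^{-1}\one_Yg .
\end{equation}
The entries of $M_Y^{-1}$ are ratios of determinants, which suggests the following problem. Fix $s\ge0$ and define costs on $\R^d$ by
\[
c(x,y)=\rho(x-y)\quad(x\ne y),\qquad c(x,x)=s .
\]
For finite $X\subset\R^d$, let $W(X)$ be the minimum of $\sum_xc(x,\sigma x)$ over permutations $\sigma$ of $X$. Let $W(X;a,b)$ be the same minimum over bijections $X\setminus\{a\}\to X\setminus\{b\}$. Below, a Poisson process always has a constant intensity in $[1,3]$, and all estimates are uniform in this intensity, in $s$, and in $E\in I$.

\begin{theorem}[Cost of long paths]\label{thm:assign}
Let $R$ be large, and let $X$ be a Poisson process in a box with sides in $[R,5R]$. With probability at least $1-\exp(-R^c)$, all $a,b\in X$ satisfy
\[
W(X;a,b)-W(X)\ge
\begin{cases}
R^{0.98},&|a-b|\ge R/30,\\
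-CR^{1/2},&\text{otherwise}.
\end{cases}
\]
\end{theorem}

\subsection{Unique continuation for decaying waves}

The second input is deterministic.

\begin{theorem}[Full-dimensional unique continuation]\label{thm:uc}
Let $E\in I$, $c_0>0$, and let $2\le m\le S$ be integers. Suppose that $\psi:\{x\in\Z^d:x_1\ge0\}\to\C$ satisfies $(-\Delta-E)\psi(x)=0$ for $x_1\ge1$, and that
\[
\max|\psi|=1,\qquad |\psi(x)|\le e^{-c_0(|x|-S)}\quad\text{for }|x|\ge S .
\]
Then, with $C=C(d,I,c_0)$,
\[
\#\bigl\{x:\ 0\le x_1\le m,\ |\psi(x)|\ge S^{-Cm}\bigr\}\ge\frac{m^d}{2\,d!}.
\]
\end{theorem}

Decay in the transverse directions is essential. For $d=3$ and suitable $\kappa>0$, the function $e^{-\kappa x_1}(-1)^{x_2}\one_{\{x_2=x_3\}}$ solves the equation and is supported on a plane.

\subsection{From good sites to localization}

A \emph{region} is either $\Z^d$ or a half-space $\{\pm x_1\ge a\}$ with $a\in\ell\Z$. For a set $\Omega$, write $H_\Omega=-\Delta-\lambda\one_{\Xi\cap\Omega}$. This operator still acts on all of $\Z^d$.

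\begin{definition}
Fix $E\in I$, an integer $R\ge3$, and $\gamma>0$, and put $L=\ell R$. A site $z\in\ell\Z^d$ is \emph{$(R,\gamma)$-good} if
\begin{equation}\label{eq:good}
|u(x)|\le e^{\ell R^{3/4}}\max_{B(z,L)}|(H_\Omega-E)u|+e^{-\gamma L}\max_{B(z,L+1)}|u|
\end{equation}
for every region $\Omega$, every $u:\Z^d\to\C$, and every $x\in B(z,\ell)$. Otherwise $z$ is \emph{bad}.
\end{definition}

This property depends only on $\Xi\cap B(z,L)$. Put $R_0=\lceil\log\ell\rceil$ and $\gamma_*=R_0^{-1/10}$. Theorem~\ref{thm:assign} yields the first of the next two propositions, and Theorem~\ref{thm:uc} carries it to all scales.

\begin{proposition}[Initial scale]\label{prop:initial}
For every $K$, if $p$ is small enough, then for all $E\in I$,
\[
\PP\bigl(z\text{ is not }(R_0,2\gamma_*)\text{-good}\bigr)\le R_0^{-K}.
\]
\end{proposition}

\begin{proposition}[All scales]\label{prop:all}
There is an integer $A=A(d)\ge2$ with the following property. Put $R_{k+1}=R_k^A$. If $p$ is small enough, then for all $E\in I$ and $k\ge0$,
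\[
\PP\bigl(z\text{ is not }(R_k,\gamma_*)\text{-good}\bigr)\le R_k^{-k}.
\]
\end{proposition}

\section{Optimal assignments}\label{sec:assign}

The \emph{graph} of a permutation $\sigma$ is the undirected multigraph with edges $\{x,\sigma x\}$. A transposition gives a doubled edge, and a fixed point gives a loop, which we regard as an odd cycle.

A \emph{packing} is a function $\varphi:X\to\R$ with $\varphi(x)+\varphi(y)\le c(x,y)$ for all $x,y$, including $x=y$. An edge is \emph{tight} if equality holds. Symmetrizing the dual of the assignment problem gives
\[
W(X)=\max_\varphi\ 2\sum_{x\in X}\varphi(x).
\]
Moreover, $\sigma$ and $\varphi$ are both optimal if and only if all edges of $\sigma$ are tight. One may picture $\varphi$ as the radii of disjoint $\rho$-balls, as in \cite{Eppstein}, although negative values are allowed.

\begin{lemma}\label{lem:radii}
Let $\varphi$ be an optimal packing.
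\begin{enumerate}
\item If $y$ has distinct tight neighbors $z,z'\ne y$, then
\[
2\varphi(y)\ge\rho(y-z)+\rho(y-z')-\rho(z-z')\ge0 .
\]
\item Suppose that $X$ lies in a box with sides at least $D$, and that every cube of side $D$ in the box contains at least three points. Then $|\varphi|\le CD$, and tight edges have length at most $CD$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), add the two equalities and use $\varphi(z)+\varphi(z')\le\rho(z-z')$.

For (2), let $\sigma$ be optimal, let $z\notin\{y,\sigma y\}$, and put $z'=\sigma^{-1}z$. If $z'=z$, then $\varphi(z)=s/2\ge0$, so $\varphi(y)\le\rho(y-z)$. Otherwise
\[
2\varphi(y)\le\rho(y-z)+\rho(y-z')-\rho(z-z')\le2\rho(y-z).
\]
Thus $\varphi\le CD$. The lower bound follows from $\varphi(y)+\varphi(\sigma y)=c(y,\sigma y)\ge0$.
\end{proof}

Call $X$ \emph{generic} if no nontrivial integer combination of the numbers $\rho(x-y)$, over unordered pairs of distinct points, lies in $s\Z$. Such a combination is analytic on the connected set of tuples of distinct points. It is not constant, since it is singular where two points collide. Hence almost every configuration is generic, even if one point is prescribed.

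If $X$ is generic, all optimal permutations have the same graph $\cG(X)$. Also, no nonzero integer weighting of tight edges has zero sum at every vertex, where loops count twice. Indeed, such a weighting would have total cost zero. Consequently each component of the graph of tight edges contains at most one cycle, and that cycle is odd.

A \emph{lollipop from $x$} is a simple path $x=v_0,\dots,v_k$, with $k\ge0$, together with an odd cycle $v_k,v_{k+1},\dots,v_{k+2j},v_k$ that meets the path only at $v_k$. Its vertex set carries a permutation that uses only its edges, and so does its vertex set with $x$ removed. Put
\[
h(X,x)=W(X)-W(X\setminus\{x\}).
\]

\begin{lemma}[Removing a point]\label{lem:cavity}
Let $X$ be generic and $x\in X$. Every optimal packing satisfies $2\varphi(x)\ge h(X,x)$. There is one for which equality holds and whose restriction is optimal for $X\setminus\{x\}$. The graphs $\cG(X)$ and $\cG(X\setminus\{x\})$ differ exactly on a lollipop from $x$, which is tight for this packing. Its vertex set $T(X,x)$ is a union of components of each graph, apart from the missing point $x$.
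\end{lemma}

\begin{proof}
Restricting $\varphi$ to $X\setminus\{x\}$ gives the inequality. Now lower the cost of the loop at $x$ to $h(X,x)\le s$. The optimal value is unchanged. It is attained both by $\cG(X)$ and by $\cG(X\setminus\{x\})$ with this loop added. Any optimal packing for the modified costs therefore has the stated properties, and both graphs are tight for it.

The difference of the edge multiplicities has vertex sum $2$ at $x$ and $0$ elsewhere. A weighting of tight edges is determined by its vertex sums. So the component of $x$ contains an odd cycle, the difference alternates between $2$ and $-2$ along the path from $x$ to this cycle, and it equals $\pm1$ on the cycle. Thus the edges of the path are doubled edges of the two graphs alternately. The cycle belongs to one graph, and the other pairs the vertices $v_{k+1},\dots,v_{k+2j}$. This accounts for all edges at $T(X,x)$.
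\end{proof}

Let $\gap(X)$ be the least excess cost of a permutation that is not optimal, or $\infty$ if there is none. The next estimate is a form of the isolation lemma \cite{MVV}, with a sublevel set argument as in \cite{CCW}. Here and below we use the Mecke formula \cite[Chapter~4]{LP}: for a Poisson process $\Pi$ of intensity $\mu$, and sums over distinct points,
\[
\EE\sum_{w_1,\dots,w_k\in\Pi}F\bigl(w,\Pi\setminus\{w_1,\dots,w_k\}\bigr)=\mu^k\int\EE F(w,\Pi)\,dw .
\]

\begin{lemma}[Isolation]\label{lem:gap}
If $X$ is a Poisson process in a box of diameter at most $t$, where $t\ge2$, then $\PP(\gap(X)<\delta)\le t^C\delta^c$ for $0<\delta<1$.
\end{lemma}

\begin{proof}
If $\gap(X)<\delta$, two permutations within $\delta$ of the optimum give different multiplicities to some edge $\{w,a\}$ with $w\ne a$. Fix $Y=X\setminus\{w,a\}$. Once the images and preimages of $w$ and $a$ are specified, the least possible cost of the remaining edges depends only on $Y$. Therefore
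\begin{equation}\label{eq:sublevel}
|n\rho(w-a)+F(w)+G(a)|<3\delta ,
\end{equation}
where $n\in\{\pm1,\pm2\}$ and $(F,G)$ belongs to a list of at most $C(|Y|+2)^8$ pairs of functions determined by $Y$. By the Mecke formula, it suffices to bound the measure of the set \eqref{eq:sublevel} by $t^C\delta^c$.

Discard the pairs with $|w-a|<\eta=\delta^{1/10}$, and cover the rest by products of cubes of side $c\eta$. On each product there is a coordinate $i$ with $\partial_i^2\rho(w-a)\ge c/t$. Fix the other coordinates, and let $\alpha$ be the density of \eqref{eq:sublevel} in the remaining square. By two applications of the Cauchy--Schwarz inequality, a proportion at least $\alpha^4$ of the axis-parallel rectangles have all four corners in the set. The alternating sum over the corners eliminates $F$ and $G$, so these rectangles have area at most $Ct\delta$. Hence $\alpha^4\le C(t\delta/\eta^2)^{1/2}$.
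\end{proof}

\section{The cutting estimate}\label{sec:cut}

We now show that the effect of removing one point is local. Given a long lollipop, we replace one of its vertices by a small triangle. The lollipop then ends at this triangle, and the probability changes by a controlled factor.

\begin{proposition}[Cutting estimate]\label{prop:cut}
Let $t$ be large, let $\Pi$ be a Poisson process in a closed box $\Lambda$ with sides in $[t,t^2]$, and let $x\in\Lambda$. Then
\[
\PP\bigl(T(\Pi\cup\{x\},x)\not\subset B(x,t)\bigr)\le\exp(-t^c).
\]
\end{proposition}

\begin{proof}
Write $X=\Pi\cup\{x\}$ and $Z=\max\{|y-x|:y\in T(X,x)\}$. Let $D=t^\epsilon$, where $\epsilon>0$ is chosen at the end. We will find an event $\mathcal A$ with $\PP(\mathcal A^c)\le\exp(-t^c)$ such that, for $t/2\le r\le t$,
\begin{equation}\label{eq:hazard}
\PP\bigl(Z>r+2\sqrt t,\ \mathcal A\bigr)\le D^C\,\PP\bigl(r<Z\le r+2\sqrt t\bigr).
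\end{equation}
Here $C$ does not depend on $\epsilon$. Choose $\epsilon$ so that $D^C\le t^{1/4}$. Then \eqref{eq:hazard} gives
\[
(1+t^{-1/4})\,\PP(Z>r+2\sqrt t)\le\PP(Z>r)+\PP(\mathcal A^c),
\]
and $\lfloor\sqrt t/4\rfloor$ iterations prove the proposition.

\emph{Step 1: a place to cut.} Tile space by cubes of side $D$, and let $\eta=D^{-C_1}$. Call a tile \emph{clean} if the points of $\Pi$ within distance $C_0D$ of it satisfy three conditions: none is within $\eta$ of $\partial\Lambda$; no two are within $\eta$ of each other; and every angle formed by three of them has sine at least $\eta$. Fix $C_0$ large and then $C_1$ large. A tile then fails to be clean with probability at most $1/D$, and these events have bounded range of dependence.

Let $\mathcal A$ be the following event. Every cube of side $D$ in $\Lambda$ contains between $3$ and $D^{d+1}$ points of $\Pi$, and no sequence of unclean tiles, with consecutive distances at most $C_0D$, has diameter $\sqrt t/2$ or more. Poisson tail bounds and a count of such sequences give $\PP(\mathcal A^c)\le\exp(-t^c)$.

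List the lollipop as $v_0,v_1,\dots$, with cycle starting at $v_k$, and take $\varphi$ from Lemma~\ref{lem:cavity}. Call $i\ge2$ \emph{admissible} if $i<k$, or if $i-k$ is positive and even. In that case the vertices after $v_i$ form a lollipop or a path with an even number of vertices, so they carry a tight permutation. Among any three consecutive indices $i\ge2$, one is admissible.

Suppose that $\mathcal A$ holds and $Z>r+2\sqrt t$. The steps of the lollipop have length at most $CD$. Between its first exits from $B(x,r)$ and $B(x,r+\sqrt t)$ it therefore visits a clean tile. One of the next three vertices, say $w=v_i$, has an admissible index. Let $v=v_{i-1}$, and let $w'$ be the other neighbor of $w$ in the lollipop. Then:
\begin{itemize}
\item $v,w,w'$ satisfy the three conditions above and are within $CD$ of one another;
\item at most $D^C$ points of $X$ lie within $CD$ of $v$;
\item $r<\max_{j<i}|v_j-x|\le r+\frac32\sqrt t$.
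\end{itemize}
Call a pair $(v,w)$ \emph{usable} if it comes from an admissible index and has these properties. By Lemma~\ref{lem:radii}(1) and the curvature of $\rho$, a usable pair has $\varphi(v)\ge0$ and $\varphi(w)\ge3\beta$, where $\beta=c\eta^3$.

\emph{Step 2: the cut.} Write $w=v+u\theta$ with $\rho(\theta)=1$, so that $u=\varphi(v)+\varphi(w)$. Choose $a,b\in\R^d$ with $\rho(a-\beta\theta)\le\beta/10$ and $\rho(b-\beta\theta)\le\beta/10$. Put
\[
e=\tfrac12\bigl(\rho(a)+\rho(b)-\rho(a-b)\bigr)\in[0.8\beta,1.1\beta],\qquad u'=\varphi(v)+e .
\]
Form $X'$ by replacing $w$ with
\[
w_1=v+u'\theta,\qquad w_2=w_1+a,\qquad w_3=w_1+b .
\]
These points are within $C\beta$ of the segment $[v,w]$, so they lie in $\Lambda$. Define $\varphi(w_1)=e$, $\varphi(w_2)=\rho(a)-e$ and $\varphi(w_3)=\rho(b)-e$. The edge $\{v,w_1\}$ and the three sides of the triangle are tight. Since $w-w_1=(\varphi(w)-e)\theta$ and $\varphi(w)-e\ge\beta$, we have
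\[
\varphi(w_1)+\rho(w-w_1)=\varphi(w),\qquad
\varphi(w_j)+\rho(w-w_j)\le\varphi(w)-2e+\beta/5\le\varphi(w)\quad(j=2,3).
\]
By the triangle inequality, $\varphi$ is a packing of $X'$.

The points $v_0,\dots,v_{i-1},w_1,w_2,w_3$ form a tight lollipop. The later vertices of the old lollipop carry a tight permutation, and so does $X\setminus T(X,x)$. Hence $\varphi$ is optimal for both $X'$ and $X'\setminus\{x\}$, which gives
\begin{equation}\label{eq:sameh}
h(X',x)=2\varphi(x)=h(X,x).
\end{equation}
If $X'$ is generic, then its lollipop from $x$ is the new one, and its value of $Z$ lies in $(r,r+2\sqrt t]$.

\emph{Step 3: comparison of measures.} Fix $Y=X\setminus\{w\}$, the point $v\in Y$, and $\theta,a,b$. Let $U$ be the set of $u$ for which $(v,v+u\theta)$ is usable, and let $U'$ be the set of resulting values $u'$.

In each of $\cG(X)$ and $\cG(X\setminus\{x\})$, the neighbors of $w$ lie in $\{v,w'\}$. Given these neighbors, the cost of the other edges depends only on $Y$. Thus for $u\in U$,
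\[
h(X,x)=n\bigl(u-\rho(v+u\theta-w')\bigr)+\text{const},\qquad n\in\{\pm1,\pm2\},
\]
and there are at most $D^C$ possible functions on the right. The bracket has derivative $1-\nabla\rho(w-w')\cdot\theta$. This is nonnegative for all $u$, and it is at least $c\eta^2$ when the angle condition holds. The values of $h(X,x)$ for $u\in U$ therefore fill a set of measure at least $D^{-C}|U|$. On the other hand, $h(X',x)$ is a $C$-Lipschitz function of $u'$. By \eqref{eq:sameh},
\[
|U'|\ge D^{-C}|U| .
\]

By the Mecke formula and polar coordinates about $v$, the left side of \eqref{eq:hazard} is at most $D^C\,\EE\sum_{v\in Y}\int|U|\,d\theta$, with $Y$ distributed as $X$. The pairs $(a,b)$ fill a set of measure $c\beta^{2d}$, and $u'\ge0.8\beta$. So this is at most
\[
D^C\,\EE\sum_{v\in Y}\int\one\{\mathcal N\}\,dw_1\,dw_2\,dw_3 .
\]
Here $\mathcal N$ is the event that the lollipop of $Y\cup\{w_1,w_2,w_3\}$ has $r<Z\le r+2\sqrt t$ and enters the cycle $w_1w_2w_3$ through the edge $\{v,w_1\}$. A generic configuration determines $v$, $w_1$ and $\{w_2,w_3\}$. Another application of the Mecke formula proves \eqref{eq:hazard}.
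\end{proof}

\section{The initial scale estimate}\label{sec:initial}

For $a,b\in X$, put
\[
\Gamma_X(a,b)=W(X;a,b)-W(X)+\tfrac12h(X,a)+\tfrac12h(X,b).
\]
We first show that this quantity is positive for distant points, and then that it grows.

\begin{lemma}\label{lem:positive}
Let $X$ be generic and let $a\ne b$. Suppose that $T(X,a)$ and $T(X\setminus\{b\},a)$ lie within $|a-b|/10$ of $a$, and that the same holds with $a$ and $b$ exchanged. Then
\[
2\Gamma_X(a,b)\ge\min_{F\subset\{a,b\}}\gap(X\setminus F)>0 .
\]
\end{lemma}

\begin{proof}
The graph $\cG(X\setminus\{a,b\})$ differs from $\cG(X\setminus\{a\})$ only near $b$, and from $\cG(X\setminus\{b\})$ only near $a$. It is therefore obtained from $\cG(X)$ by making both changes, on $T(X,a)$ and on $T(X,b)$. It follows that
\[
W(X)+W(X\setminus\{a,b\})=W(X\setminus\{a\})+W(X\setminus\{b\}),
\]
and that the union of the four optimal graphs does not connect $a$ to $b$.

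Let $\pi$ attain $W(X;a,b)$. The pairs $(y,\pi y)$ and $(\pi y,y)$, with two extra pairs $(a,a)$ and $(b,b)$, form a $2$-regular bipartite multigraph. It splits into two perfect matchings. Deleting the extra pairs leaves either permutations of $X$ and $X\setminus\{a,b\}$, or permutations of $X\setminus\{a\}$ and $X\setminus\{b\}$. In both cases their excess costs add up to $2\Gamma_X(a,b)$. They cannot both be optimal, because the edges of $\pi$ connect $b$ to $a$.
\end{proof}

Fix an optimal permutation $\sigma$. A \emph{chain} from $a$ to $b$ is a sequence $a=y_0,z_0,y_1,\dots,y_k,z_k=b$ with distinct $y_i$ and $z_i=\sigma y_i$. Its \emph{weight} is
\[
\sum_{i=1}^kc(y_i,z_{i-1})-\sum_{i=0}^kc(y_i,z_i)+\tfrac12h(X,a)+\tfrac12h(X,b).
\]
A bijection $X\setminus\{a\}\to X\setminus\{b\}$ differs from $\sigma$ along one chain and along alternating cycles, which cannot lower the cost. Hence $\Gamma_X(a,b)$ is the least weight of a chain.

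A chain can be split at a pair $(y_j,z_j)$ into the chains $y_0,\dots,z_j$ and $y_j,\dots,z_k$. By Lemma~\ref{lem:cavity},
\[
c(y_j,z_j)=\varphi(y_j)+\varphi(z_j)\ge\tfrac12h(X,y_j)+\tfrac12h(X,z_j).
\]
So the weight of a chain is at least the sum of the weights of its two parts.

\begin{proof}[Proof of Theorem~\ref{thm:assign}]
Let $t_k=N^kt_0$. We choose $N$ large, then $t_0$ large, and then $\delta_0\in(0,1]$ small. Say that a box with Poisson process $X$ \emph{fails at scale $t$} if
\[
\Gamma_X(a,b)<\delta_0t^{0.99}\quad\text{for some }a,b\in X\text{ with }|a-b|\ge t .
\]
Let $q_k$ be the supremum of the probability of failure at scale $t_k$, over boxes with sides in $[t_k,N^2t_k]$. Proposition~\ref{prop:cut}, Lemmas~\ref{lem:gap} and~\ref{lem:positive}, and the Mecke formula give $q_0\le\exp(-t_0^c)$ when $\delta_0$ is small. We claim that
\begin{equation}\label{eq:recursion}
q_{k+1}\le CN^{6d}q_k^2+\exp(-t_k^c).
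\end{equation}

Write $t=t_k$, and let $\Lambda$ have sides in $[Nt,N^3t]$. Its \emph{sub-boxes} are the sets $\Lambda\cap B(z,10t)$, where $z\in t\Z^d$ is within $t$ of $\Lambda$. Outside an event of probability $\exp(-t^c)$, the following hold.
\begin{enumerate}
\item All optimal packings satisfy $|\varphi|\le C\sqrt t$, and $|h(X,\cdot)|\le C\sqrt t$.
\item $\Gamma_X(a,b)\ge0$ whenever $|a-b|\ge t$.
\item Let $\Lambda'$ be a sub-box, and let $y\in X\cap\Lambda'$ be at distance at least $5t$ from $\Lambda\setminus\Lambda'$. Then $y$ has the same component in $\cG(X)$ and $\cG(X\cap\Lambda')$, and $h(X,y)=h(X\cap\Lambda',y)$.
\end{enumerate}
Property (1) follows from Lemmas~\ref{lem:radii} and~\ref{lem:cavity}, and (2) from Proposition~\ref{prop:cut} and Lemma~\ref{lem:positive}. For (3), shrink $\Lambda$ to $\Lambda'$ by moving one face at a time. Points leave one by one, and each leaves a Poisson process in a box. By Proposition~\ref{prop:cut} and the Mecke formula, each departure changes the optimal graph only within distance $t$. The same holds for all the sets $X\setminus\{y\}$, again by the Mecke formula. Since $T(X,y)$ and $T(X\cap\Lambda',y)$ lie in $B(y,t)$ with the required probability, (3) follows.

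Assume (1)--(3), and assume that no two disjoint sub-boxes fail at scale $t$. Consider a chain from $a$ to $b$ with $|a-b|\ge Nt$. In terms of an optimal packing, its weight equals
\[
\sum_{i=1}^k\bigl(c(y_i,z_{i-1})-\varphi(y_i)-\varphi(z_{i-1})\bigr)+O(\sqrt t),
\]
and all summands are nonnegative. If some step has length at least $t/10$, the weight is at least $ct\ge(Nt)^{0.99}$.

Otherwise, for each $1\le j<\lfloor N/40\rfloor$, take the part of the chain from the first $y_i$ with $|y_i-a|\ge40jt$ to the first later $z_{i'}$ with $|z_{i'}-y_i|\ge t$. These parts lie in the middles of pairwise disjoint sub-boxes. By (3), each is a chain of the same weight for its sub-box, once odd cycles are oriented consistently. All but at most one of them therefore have weight at least $\delta_0t^{0.99}$. Every part, including those in between, has endpoints at least $t$ apart, so it has nonnegative weight by (2). The total weight is at least $(N/40-3)\delta_0t^{0.99}\ge\delta_0(Nt)^{0.99}$. Disjoint sub-boxes are independent, so \eqref{eq:recursion} follows.

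By induction, \eqref{eq:recursion} gives $q_k\le\exp(-t_k^{c'})$ for some $c'>0$ with $N^{c'}\le3/2$. Given $R$, choose $k$ with $t_k\le R/30<Nt_k$. Together with the bound $|h|\le CR^{1/2}$, this proves the first case of the theorem. The second case follows from $W(X;a,b)\ge W(X)-\varphi(a)-\varphi(b)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:initial}]
Write $R=R_0$ and $L=\ell R$. Only $O(R)$ regions are distinct near $z$, so we may fix $\Omega$. If $\Omega$ misses $B(z,L)$, put $Y=\varnothing$; the bounds below then follow from \eqref{eq:g}. Otherwise put $Y=\Xi\cap\Omega\cap B(z,2L)$.

Realize $\Xi$ as the set of $x$ for which $\ell^{-1}(x+[0,1)^d)$ contains a point of a Poisson process of intensity $-\ell^d\log(1-p)$. Let $X$ consist of the points that correspond to $Y$, and take
\[
s=\min\bigl\{R^2,\ \ell^{-1}\log_+|g(0)-\lambda^{-1}|^{-1}\bigr\}.
\]
Except with probability $\exp(-R^c)+R^C\ell^{-c}$, the correspondence between $X$ and $Y$ is bijective, $X$ is generic, $2\le|X|\le R^{d+1}$, $\gap(X)\ge\ell^{-1/2}$, and the conclusion of Theorem~\ref{thm:assign} holds. This probability is smaller than any fixed negative power of $R$.

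By \eqref{eq:g}, the entries of $M_Y$ have modulus $\exp(-\ell c(x,y)+O(\log\ell))$. The one exception is that this is only an upper bound on the diagonal when $s=R^2$. In that case optimal permutations have no fixed point. All optimal permutations contribute the same signed term to $\det M_Y$, because they have the same graph. Since $|X|$ is polylogarithmic in $\ell$, the other terms are negligible. Cramer's rule gives
\[
|M_Y^{-1}(a,b)|\le\exp\bigl(-\ell\,(W(X;a,b)-W(X))+\sqrt\ell\bigr).
\]
By Theorem~\ref{thm:assign} and \eqref{eq:BS}, the kernel of $(-\Delta-\lambda\one_Y-E)^{-1}$ is at most $\exp(C\ell R^{1/2})$ everywhere. It is at most $\exp(-\ell R^{0.97})$ when $|x-y|\ge L/2$. Apply this resolvent to $(-\Delta-\lambda\one_Y-E)(\one_{B(z,L)}u)$ to obtain \eqref{eq:good} with $\gamma=2\gamma_*$.
\end{proof}

\section{Unique continuation in a half-space}\label{sec:uc}

We show that multiplying $\psi$ by polynomials produces many quantitatively independent functions. Multiplication by a polynomial is also used by Bou-Rabee \cite{BR}, who chooses one that vanishes at the large values of a harmonic function. Here we estimate a Gram determinant instead.

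\begin{proof}[Proof of Theorem~\ref{thm:uc}]
Write $x=(x_1,x')$ and $f=\psi(0,\cdot)$. By the maximum principle $\max|f|=1$. Taking the Fourier transform in $x'$ gives
\[
\hat\psi(x_1,\theta)=e^{-x_1\kappa(\theta)}\hat f(\theta),\qquad
2\cosh\kappa(\theta)=2-E+\sum_{i=2}^d(2-2\cos\theta_i),\quad\kappa>0 .
\]
With normalized measure on the torus, $\|\hat f\|_2\ge1$ and $\|\hat f\|_\infty\le CS^{d-1}$.

Give the polynomials on $\R^d$ of degree at most $m$ the norm in which the monomials are orthonormal. This space has dimension $n=\binom{m+d}{d}\ge m^d/d!$. Let $\Phi(P)$ be the restriction of $P\psi$ to the slab $\{0\le x_1\le m\}$, with the $\ell^2$ norm. The decay hypothesis gives $\|\Phi\|\le S^{Cm}$.

Let $P$ have degree at most $j$, and let $P_j$ be its homogeneous part of degree $j$. Then
\[
e^{x_1\kappa}\,\widehat{P\psi}(x_1,\cdot)=e^{x_1\kappa}P(x_1,i\partial_\theta)\bigl(e^{-x_1\kappa}\hat f\bigr)
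\]
is a polynomial in $x_1$ of degree at most $j$. Its coefficient of $x_1^j$ is $q\hat f$, where $q=P_j(1,-i\nabla\kappa)$. This coefficient is a $j$th finite difference divided by $j!$, so
\begin{equation}\label{eq:top}
\|\Phi(P)\|\ge C^{-m}\|q\hat f\|_2 .
\end{equation}

Suppose that $\|P_j\|=1$. The function $q$ is analytic and bounded by $C^m$ in a fixed complex neighborhood of the torus. The Hessian of $\kappa$ at $0$ is nondegenerate, so the image of $\nabla\kappa$ contains a fixed ball. Hence $|q(\theta_0)|\ge C^{-m}$ for some real $\theta_0$. Apply Cartan's estimate \cite[Lecture~11]{Levin} on each line through $\theta_0$ and integrate in polar coordinates. This gives
\[
\bigl|\{\theta:|q(\theta)|<e^{-um}\}\bigr|\le Ce^{-cu},\qquad u>0 .
\]
For $u=C\log S$, this set carries at most half of $\|\hat f\|_2^2$. Thus \eqref{eq:top} yields
\[
\|\Phi(P)\|\ge S^{-Cm}\|P_j\|,
\]
whatever the lower-order terms of $P$ are.

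Orthogonalizing the images degree by degree shows that $\det(\Phi^*\Phi)\ge S^{-Cmn}$. All singular values of $\Phi$ are at most $S^{Cm}$. So at least $n/2$ of them are at least $S^{-C'm}$, for a larger constant $C'$.

Let $Z$ be the set of points of the slab where $|\psi|\ge S^{-C''m}$. Off $Z$ we have $|\psi|^2\le S^{-C''m}|\psi|$. The decay hypothesis then gives $\|\one_{Z^c}\Phi\|<S^{-C'm}$ for $C''$ large. Hence $\one_Z\Phi$ has rank at least $n/2$, and $|Z|\ge n/2$.
\end{proof}

\section{Removing resonances}\label{sec:res}

This section supplies the substitute for a Wegner estimate. As in \cite{BK,Imbrie,LLZ}, we reveal the potential gradually and change it at influential sites. We measure each resonance against its own tail in the unrevealed half-space.

Fix $E\in I$ and an integer $J\ge1$. Let $R\ge\log\ell$ be an integer that is large in terms of $J$, and let $L=\ell R$. In this section, good means $(R,\gamma)$-good for a fixed $\gamma\in[R^{-1/10},1]$. Put $A_0=(d+5)^2+d+7$. Let $r\in\ell\Z$ satisfy $\ell R^{A_0}\le r\le\ell R^{A_0+J}$, and put
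\[
S=\lceil rR^{1/5}\rceil,\qquad U=B(0,S).
\]
Fix $z_1,\dots,z_J\in B(0,r/2)$, not necessarily distinct, and let $Z_0=\bigcup_iB(z_i,4L)$. Let $\mathcal E$ be the event that $|\Xi\cap Z_0|\le R^{d+1}$ and that all sites of $\ell\Z^d\cap U$ farther than $2L$ from $\{z_1,\dots,z_J\}$ are good.

\begin{proposition}\label{prop:wegner}
Fix a region $\Omega$. Outside an event of probability at most $e^{-R}$, the event $\mathcal E$ implies that
\begin{equation}\label{eq:cluster}
|u(x)|\le e^{Cr}\max_U|(H_\Omega-E)u|+\tfrac12\max_U|u|
\end{equation}
for all $u:\Z^d\to\C$ and $x\in B(0,r)$.
\end{proposition}

If $\Omega$ misses $B(0,2r)$, this follows from \eqref{eq:g}. Otherwise we may assume, after a reflection, that $\Omega\supset\{x_1\ge2r\}$. We use the parameters
\[
m=\ell R^{d+3},\quad\sigma=e^{-\ell R^{d+5}},\quad\varepsilon=e^{-\ell R^{d+6}},\quad\tau=\ell R^{d+7},\quad j_*=R^{(d+5)^2},\quad\gamma'=R^{-1/8}.
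\]
Note that $j_*\tau\le r$, that $\log S=O_J(R)$, and that $\gamma'S/r\to\infty$ as $R\to\infty$. Any fixed power of $S$ is at most $e^L$.

\subsection{Absorbing operators}

Put $t_j=3r+j\tau$ for $0\le j\le j_*$, and $t_\infty=\infty$. Let $Z=Z_0\cup\{|x|>S-3L\}$, and define
\[
Y_j=\Xi\cap\Omega\cap U\cap\{x_1\le t_j\},\qquad
K_j=-\Delta-E-(\lambda+i\one_Z)\one_{Y_j}.
\]
These operators are complex symmetric. Call the index $j$ \emph{regular} if $K_j$ is invertible and
\begin{equation}\label{eq:regular}
|K_j^{-1}(x,y)|\le
\begin{cases}
e^{C_2L}\exp\bigl(-\gamma'\min(|x-y|,S)\bigr),&|y|\le S/2,\\
e^{C_2L},&\text{otherwise}.
\end{cases}
\end{equation}
This property depends only on $Y_j$.

\begin{lemma}\label{lem:regular}
If $C_2$ is a large constant, then on $\mathcal E$ all indices are regular.
\end{lemma}

\begin{proof}
Let $K_jv=f$ with $v\in\ell^2$, and put $a=\max_{Y_j\cap Z}|v|$. Suppose first that $x$ is within $3L$ of some $z_i$, or that $|x|>S-2L$. Then $Y_j\cap B(x,L-1)\subset Z$. The identity $v=g*(f+(\lambda+i\one_Z)\one_{Y_j}v)$ gives
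\[
|v(x)|\le C(\|f\|_\infty+a)+Ce^{-cL}\|v\|_\infty .
\]
For any other $x$, a nearest site $z\in\ell\Z^d$ is good. On $B(z,L)$, the set $Y_j$ coincides with $\Xi\cap\Omega$ or with $\Xi\cap\{x_1\le t_j\}$, so \eqref{eq:good} applies. Together these bounds give
\[
\|v\|_\infty\le Ce^{\ell R^{3/4}}(\|f\|_\infty+a).
\]
The imaginary part of $\langle v,K_jv\rangle$ gives $a^2\le\|v\|_\infty\|f\|_1$. Hence $K_j$ is injective. It is a finite-rank perturbation of $-\Delta-E$, so it is invertible. Taking $f=\delta_y$ gives $|K_j^{-1}(x,y)|\le e^L$.

Now let $v=K_j^{-1}\delta_y$ with $|y|\le S/2$, and put $b=\min(|x-y|,S/3)$. Iterating \eqref{eq:good} shows that $|v|\le e^{CL}e^{-\gamma D/2}$ at distance $D$ from $Z\cup\{y\}$. There is a cube centered at $y$, of radius less than $b$, whose boundary has distance at least $b/(CJ)-CL$ from $Z\cup\{y\}$. If $\chi$ is its indicator, then
\[
K_j^{-1}(x,y)=-\bigl(K_j^{-1}[K_j,\chi]v\bigr)(x).
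\]
Since $\gamma/(CJ)\ge\gamma'$, this proves \eqref{eq:regular}.
\end{proof}

Let $\mathcal C=\Xi\cap\Omega\cap Z_0$ and $n=|\mathcal C|$, and assume $n\le R^{d+1}$. For regular $j$ and $\alpha\in\C^{\mathcal C}$, define
\[
\psi_j^\alpha=K_j^{-1}\alpha,\qquad\Sigma_j=1+i\one_{\mathcal C}K_j^{-1}\one_{\mathcal C}.
\]
For $j\le j_*$, define also
\[
\mathfrak t_j(\alpha)^2=\sum_{x\in U,\ x_1>t_j}|\psi_j^\alpha(x)|^2,\qquad
\|\alpha\|_j^2=\mathfrak t_j(\alpha)^2+\varepsilon^{2j}e^{-2C_3r}\|\alpha\|^2 .
\]
The constant $C_3$ is fixed below. We have $\|\alpha\|_j\ge e^{-(C_3+1)r}\|\alpha\|$, so \eqref{eq:regular} gives
\begin{equation}\label{eq:far}
|\psi_j^\alpha(x)|\le e^{-r}\|\alpha\|_j\qquad\text{for }|x|\ge S/3 .
\end{equation}

\begin{lemma}\label{lem:tails}
There is $B=e^{CL}$ such that the following hold whenever $j<k$ are regular.
\begin{enumerate}
\item $\|\alpha\|_j\le B\|\alpha\|$, and $|\psi_k^\alpha(x)|\le B\|\alpha\|_j$ for $x\in U$ with $x_1>t_j$.
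\item $|\beta^T(\Sigma_k-\Sigma_j)\alpha|\le B\|\alpha\|_j\|\beta\|_j$.
\item If $k=j+1\le j_*$, then $\|\alpha\|_{j+1}\le2\varepsilon\|\alpha\|_j$.
\item $\|\alpha\|\le e^{Cr}\bigl(\mathfrak t_j(\alpha)+\|\Sigma_j\alpha\|\bigr)$, with $C$ independent of $C_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $V=(\lambda+i\one_Z)\one_{Y_k\setminus Y_j}$. The resolvent identity gives
\begin{equation}\label{eq:resolvent}
\psi_k^\alpha-\psi_j^\alpha=K_k^{-1}V\psi_j^\alpha=K_j^{-1}V\psi_k^\alpha .
\end{equation}
Together with \eqref{eq:regular}, this proves (1). By symmetry, the form in (2) equals $i\sum_xV(x)\psi_j^\beta(x)\psi_k^\alpha(x)$, which proves (2).

The function $\psi_j^\alpha$ solves the free equation for $x_1>t_j$. By \eqref{eq:far} and the maximum principle, it is at most $e^{-c(x_1-t_j-1)}\|\alpha\|_j$ there. Evaluate the first identity in \eqref{eq:resolvent} at a point $x$ with $x_1>t_{j+1}$. Each site $y$ in the sum has one of three properties: $|y|\ge S/3$; or $y_1>t_j+\tau/2$; or $|y|<S/3$ and $|x-y|\ge\tau/2$. These give the factors $e^{-r}$, $e^{-c\tau}$ and $e^{-\gamma'\tau/2}$, respectively. All three are smaller than $\varepsilon^2$, and (3) follows.

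Finally, $(H_{Y_j}-E)\psi_j^\alpha=\Sigma_j\alpha$ on $B(0,10r)$. This equation expresses the value at $x-e_1$ through the values at $x$ and its other neighbors. Solving it from right to left for at most $5r+2$ steps bounds $\psi_j^\alpha$ on $B(0,r)$ by the right side of (4). Since $\alpha=\Sigma_j\alpha-i\one_{\mathcal C}\psi_j^\alpha$, this proves (4).
\end{proof}

\subsection{Counting resonances}

Let $X_j$ be the symmetric matrix of the bilinear form $\beta^T\Sigma_j\alpha$ in a basis that is orthonormal for $\|\cdot\|_j$. Let $\nu_j$ be the number of its singular values that are at most $2B$. To express the randomness, first declare each site a \emph{candidate} with probability $2p$, and then keep each candidate as an impurity according to a fair coin. Let $\mathcal F_j$ be generated by the candidates and coins in $\{x_1\le t_j\}$.

\begin{lemma}[One step]\label{lem:step}
Let $j<j_*$ be regular. If $j+1$ is regular, then $\nu_{j+1}\le\nu_j$. If $\nu_j\ge1$, then
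\[
\PP\bigl(j+1\text{ is not regular, or }\nu_{j+1}<\nu_j\ \big|\ \mathcal F_j\bigr)\ge\tfrac14R^{-d^2-8d-1}.
\]
\end{lemma}

\begin{proof}
Write $\nu=\nu_j$, and use coordinates that are orthonormal for $\|\cdot\|_j$. Let $X$ be the matrix of $\Sigma_{j+1}$ in these coordinates. By Lemma~\ref{lem:tails}(2), all but $\nu$ singular values of $X$ exceed $B$. By Lemma~\ref{lem:tails}(3), passing from $X$ to $X_{j+1}$ multiplies each singular value by at least $(2\varepsilon)^{-2}$. Hence $\nu_{j+1}\le\nu$.

Say that the step \emph{fails} if $j+1$ is regular and $\nu_{j+1}=\nu\ge1$. In that case $X$ has $\nu$ singular values at most $\theta=8B\varepsilon^2$. Let $\mathcal S$ be the span of the corresponding right singular vectors.

\emph{Step 1: resonant vectors have a tail.} Let $\alpha\in\mathcal S$ with $\|\alpha\|_j=1$. By Lemma~\ref{lem:tails}(1),(2), we have $\|\Sigma_j\alpha\|\le2B^2$. Part (4) then gives $\|\alpha\|\le e^{Cr}$. We fix $C_3$ larger than this constant, so that $\mathfrak t_j(\alpha)\ge1/2$.

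\emph{Step 2: candidates see every tail.} Consider any $\alpha$ with $\|\alpha\|_j=1$ and $\mathfrak t_j(\alpha)\ge1/2$. The maximum of $|\psi_j^\alpha|$ on $\{x_1>t_j\}$ lies between $cS^{-d}$ and $1$. By \eqref{eq:far} and the maximum principle, $\psi_j^\alpha$ decays exponentially outside $U$. Theorem~\ref{thm:uc} therefore shows that
\[
\mathcal V(\alpha)=\bigl\{z:\ t_j<z_1\le t_j+m+1,\ |\psi_j^\alpha(z)|\ge\sigma\bigr\}
\]
has at least $cm^d$ elements. They all lie in $B(0,S/3)$.

The family of these sets is $\mathcal F_j$-measurable. Each is cut out by at most $(2S)^d$ affine inequalities in the Hermitian matrix $\alpha\alpha^*$. So the family has at most $S^{Cn^2}\le\exp(R^{2d+4})$ members. A given member contains no candidate with probability at most $\exp(-cpm^d)\le\exp(-cR^{2d+6})$. This is the usual $\varepsilon$-net bound \cite{HW}. With conditional probability at least $1/2$, every $\mathcal V(\alpha)$ thus contains a candidate, and every cube of radius $\ell R^{d+6}$ in $U$ contains at most $R^{d(d+7)}$ candidates with $x_1>t_j$. Fix candidates with these properties.

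Restrict the functions $\psi_j^\alpha$ to the candidates in $B(0,S/3)\cap\{t_j<z_1\le t_j+m+1\}$. They form a space of dimension at most $n$. Choose at most $n$ of these candidates that maximize the absolute value of the evaluation determinant. By Cramer's rule, for each $\alpha$ as above one of the chosen points $z$ satisfies $|\psi_j^\alpha(z)|\ge\sigma/n$.

Let $F$ be the set of candidates with $t_j<x_1\le t_{j+1}$ that lie within $\ell R^{d+6}$ of a chosen point. Then $|F|\le R^{d^2+8d+1}$, and $F$ does not depend on the new coins. Suppose that the step fails, and take a unit vector $\alpha\in\mathcal S$. Evaluate the second identity in \eqref{eq:resolvent} at $z$. By \eqref{eq:regular} and Lemma~\ref{lem:tails}(1), the sites outside $F$ contribute less than $\sigma^2$. Hence
\begin{equation}\label{eq:visible}
|\psi_{j+1}^\alpha(x)|\ge\sigma^2\qquad\text{for some }x\in F .
\end{equation}

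\emph{Step 3: one coin removes a resonance.} Reverse the coin at $x$, and suppose that the step fails again, with matrix $X'$ and space $\mathcal S'$. The operator $K_{j+1}$ has changed by $\pm\lambda\delta_x\delta_x^T$. The rank-one formula and \eqref{eq:regular} give
\[
X'=X+\zeta ww^T,\qquad w^T\beta=\psi_{j+1}^\beta(x),\qquad\|w\|\le B,\qquad|\zeta|\ge1/B,
\]
provided that the constant in $B$ is large enough. Let $\alpha'\in\mathcal S'$ be a unit vector. Both matrices are symmetric, so $|\alpha'^T(X'-X)\alpha|\le2\theta$. With \eqref{eq:visible}, this gives
\[
|\zeta\,w^T\alpha'|\le2\theta\sigma^{-2},\qquad\|X\alpha'\|\le3B\theta\sigma^{-2}.
\]
The remaining singular values of $X$ exceed $B$, so $\alpha'$ is within $3\theta\sigma^{-2}$ of $\mathcal S$. Since $\dim\mathcal S'=\dim\mathcal S$, some $\alpha''\in\mathcal S'$ satisfies $\|\alpha''-\alpha\|\le6\theta\sigma^{-2}$. Then
\[
\sigma^2\le|w^T\alpha|\le|w^T\alpha''|+B\|\alpha''-\alpha\|\le10B\theta\sigma^{-2},
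\]
which contradicts the choice of $\varepsilon$.

Every failing coin sequence is thus one reversal in $F$ away from a sequence that does not fail. The latter have probability at least $1/(|F|+1)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wegner}]
Put $\tilde\nu_j=\nu_j$ if $n\le R^{d+1}$ and the indices $0,\dots,j$ are regular, and put $\tilde\nu_j=0$ otherwise. Since $\tilde\nu_j\le R^{d+1}$, Lemma~\ref{lem:step} gives
\[
\EE(\tilde\nu_{j+1}\mid\mathcal F_j)\le\bigl(1-\tfrac14R^{-d^2-9d-2}\bigr)\tilde\nu_j .
\]
Hence $\PP(\tilde\nu_{j_*}>0)\le e^{-R}$. Outside this event, $\mathcal E$ implies $\nu_{j_*}=0$ by Lemma~\ref{lem:regular}. Lemma~\ref{lem:tails}(2), with $k=\infty$, then gives $\|\Sigma_\infty^{-1}\|\le e^{2(C_3+1)r}$.

Let $\chi$ be the indicator of $B(0,S/2)$, and put
\[
v=K_\infty^{-1}\bigl(\chi(H_\Omega-E)u+[H_\Omega,\chi]u\bigr).
\]
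Then $\chi u=v-iK_\infty^{-1}\one_{\mathcal C}u$. Restricting to $\mathcal C$ gives $\Sigma_\infty(u|_{\mathcal C})=v|_{\mathcal C}$. Therefore
\[
\max_{B(0,r)}|u|\le e^{Cr}\max_{B(0,r)}|v|
\le e^{C'r}\Bigl(\max_U|(H_\Omega-E)u|+e^{-\gamma'S/3}\max_U|u|\Bigr).
\]
Since $\gamma'S/r\to\infty$, this proves \eqref{eq:cluster}.
\end{proof}

\section{Induction on scales and proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Proposition~\ref{prop:all}]
Take $A=4A_0+8$, $J=2A$ and $K=2Ad+4$. Put $\gamma_0=2\gamma_*$ and $\gamma_{k+1}=\gamma_k(1-3/R_k)$. Then $\gamma_k\ge\gamma_*\ge R_k^{-1/10}$ for small $p$. Let $q_k$ be the probability that a site is not $(R_k,\gamma_k)$-good. We prove $q_k\le R_k^{-K-k}$ by induction. The case $k=0$ is Proposition~\ref{prop:initial}.

Write $R=R_k$, $L=\ell R$ and $L'=\ell R^A$. Choose a maximal family of bad sites in $B(0,2L')$ with mutual distances greater than $2L$, and call them \emph{seeds}. By independence, there are more than $J$ seeds with probability at most $(CR^{Ad}q_k)^{J}$. Assume that there are at most $J$.

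Put $r_i=\ell\lceil R^{A_0+i/4}\rceil$ and $S_i=\lceil r_iR^{1/5}\rceil$. Start at $i=0$ with all seeds as \emph{centers}. Whenever two centers are within $3S_i$, discard one and increase $i$ by one. This stops at some $i<J$; write $r=r_i$ and $S=S_i$. The centers are more than $3S$ apart, every seed is within $r/2$ of a center, and $S\le\ell R^{3A/4-1}$.

There are at most $R^{C}$ choices of $i$, of a center, of the seeds near it, and of the relevant part of a region. We apply Proposition~\ref{prop:wegner} to all these choices, and a binomial tail bound to the number of impurities near the seeds. Outside an event of probability $e^{-R/2}$, the estimate \eqref{eq:cluster} then holds around every center in $B(0,L')$, for every region.

Fix $\Omega$ and $u$. At each point of $B(0,L'-3S)$, either \eqref{eq:good} or \eqref{eq:cluster} applies. Start in $B(0,\ell)$ and iterate these estimates until the point leaves $B(0,L'-3S)$. Each step has a factor at most $1/2$, so the source terms sum to at most
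\[
2e^{Cr}\max_{B(0,L')}|(H_\Omega-E)u|\le e^{\ell R^{3A/4}}\max_{B(0,L')}|(H_\Omega-E)u| .
\]
If the iteration never ends, no other term remains. Otherwise, the steps that use \eqref{eq:cluster} stay in at most $J$ cubes of radius $S$. So at least $(L'-(2J+4)S)/(L+2\ell)$ steps use \eqref{eq:good}, and their factors multiply to at most $e^{-\gamma_{k+1}L'}$. Thus the origin is $(R^A,\gamma_{k+1})$-good, and
\[
q_{k+1}\le\bigl(CR^{Ad-K-k}\bigr)^{2A}+e^{-R/2}\le R^{-A(K+k+1)} .\qedhere
\]
\end{proof}

The last step follows the standard arguments of \cite{vDK,GK}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $p$ as in Proposition~\ref{prop:all}, and put $L_k=\ell R_k$. Constants may now depend on $p$. For $x\in\Z^d$, let $z$ be a nearest site of $\ell\Z^d$. Let $\mathcal B_k(x)$ be the set of $E\in I$ for which the quadratic form
\[
3e^{2\ell R_k^{3/4}}\sum_{B(z,L_k)}|(H-E)u|^2+3e^{-2\gamma_*L_k}\sum_{B(x,2L_k)}u^2-u(x)^2
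\]
on real functions on $B(x,2L_k)$ is not positive definite. By Proposition~\ref{prop:all}, each $E\in I$ lies in $\mathcal B_k(x)$ with probability at most $R_k^{-k}$. By Sylvester's criterion, $\mathcal B_k(x)$ is a union of at most $L_k^C$ closed intervals.

If two such unions intersect, then an endpoint of one lies in the other. Independence therefore gives
\begin{equation}\label{eq:two}
\PP\bigl(\mathcal B_k(x)\cap\mathcal B_k(y)\ne\varnothing\bigr)\le2L_k^CR_k^{-k},\qquad|x-y|\ge5L_k .
\end{equation}
If $k$ is large, $E\in I\setminus\mathcal B_k(x)$ and $Hu=Eu$, then
\begin{equation}\label{eq:contract}
|u(x)|\le e^{-\gamma_*L_k/2}\max_{B(x,2L_k)}|u| .
\end{equation}

By \eqref{eq:two} and the Borel--Cantelli lemma, the following holds almost surely for every $x$ and all large $k$: the set $\mathcal B_k(x)$ is disjoint from every $\mathcal B_k(y)$ with $5L_k\le|y-x|\le20L_{k+1}$. Let $u$ be a polynomially bounded solution at an energy $E\in I$, with $u(x)\ne0$. Then \eqref{eq:contract} fails at $x$ for large $k$, so it holds at all these points $y$. For $10L_k\le|y-x|\le10L_{k+1}$ we can iterate it $\lfloor|y-x|/(4L_k)\rfloor$ times. Hence $u$ decays exponentially. Spectrally almost every energy has a nonzero polynomially bounded solution \cite[Section~7]{Kirsch}, so (1) follows.

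For (2), put $w(y)=(1+|y-x|)^d$ and define the finite measure
\[
\mu(\cdot)=\sum_yw(y)^{-2}\langle\delta_y,\one_{(\cdot)}(H)\delta_y\rangle .
\]
Let $P_E(y,y')$ be the density of $\langle\delta_y,\one_{(\cdot)}(H)\delta_{y'}\rangle$ with respect to $\mu$. For $\mu$-almost every $E$, it solves the eigenvalue equation in each variable, and $|P_E(y,y')|\le w(y)w(y')$. Let $5L_k\le|x-y|<5L_{k+1}$. Outside the event in \eqref{eq:two}, each $E\in I$ allows \eqref{eq:contract} at $x$ or at $y$. Thus
\[
\sup_{|f|\le1}\bigl|\langle\delta_x,f(H)\one_I(H)\delta_y\rangle\bigr|\le\int_I|P_E(x,y)|\,d\mu(E)\le L_{k+1}^Ce^{-\gamma_*L_k/2}.
\]
The left side never exceeds $1$. Its expectation is therefore at most $L_{k+1}^Ce^{-\gamma_*L_k/2}+2L_k^CR_k^{-k}$, which decays faster than every power of $|x-y|$.
\end{proof}

\end{document}
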